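\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\HH}{{\cal H}}
\newcommand{\KK}{{\cal K}}
\newcommand{\DD}{{\cal D}}
\newcommand{\GG}{{\cal G}}
\newcommand{\NN}{{\cal N}}
\newcommand{\PP}{{\cal P}}
\newcommand{\TT}{{\cal T}}
\newcommand{\sE}{{\sf E}}
\newcommand{\sR}{{\sf R}}
\newcommand{\jj}{{\bf j}}

\theoremstyle{plain}
\newtheorem*{mt}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Chaos in the inviscid limit of randomly forced Ginzburg--Landau equations}
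\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Ginzburg--Landau equations with viscosity~$\nu$ and a white-in-time force of size~$\sqrt\nu$. The nonlinearity and the spectrum of the force are fixed, and no truncation is made. For the complex Ginzburg--Landau equation on the circle, we prove that the top Lyapunov exponent is at least~$\nu^{1/3+\e}$ for all small~$\nu$. We obtain the same bound for non-integrable equations with higher-order dispersion in any dimension, for all values of a mean-field coupling outside one interval that shrinks with~$\nu$. The proofs rest on the fact that the noise rotates the phase of the solution by conditionally independent Gaussian angles, and on analytic continuation in these angles.
\end{abstract}

\section{Introduction}
\label{s1}
Let $\T^d=\R^d/2\pi\Z^d$ and $A=1-\Delta$. We deal with the equation
\begin{equation}\label{1.1}
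\dot u+\nu A^\gamma u+i(A+\alpha A^\ell)u+i\bigl(\lambda|u|^2+\kappa\|u\|^2\bigr)u=\sqrt\nu\,\p_t\zeta,\qquad x\in\T^d,
\end{equation}
where $\nu\in(0,\frac12]$, $\lambda>0$, $\ell$ is a large integer, and $\|\cdot\|$ is the $L^2$ norm. Two cases will be treated.
\begin{itemize}
\item[\bf(A)] $d=\gamma=1$ and $\alpha=\kappa=0$. This is the complex Ginzburg--Landau equation on the circle.
\item[\bf(B)] $d\ge1$ is arbitrary, $\gamma>d/2$ is an integer, $\alpha>0$ is arbitrarily small, and $\kappa$ ranges over a fixed interval $[-\kappa_0,\kappa_0]$.
\end{itemize}
The force is given by $\zeta=\sum_{j\in\Z^d}b_j\beta_j(t)e_j(x)$. Here $e_j$ are the normalised exponentials, $\beta_j$ are independent complex Brownian motions, and
\begin{equation}\label{1.2}
\sum_j\langle j\rangle^{2\ell}b_j^2<\infty,\qquad b_j\ge c\,\langle j\rangle^{-\ell-\gamma},\qquad\langle j\rangle^2=1+|j|^2.
\end{equation}
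For instance, one can take $b_j=\langle j\rangle^{-\ell-\gamma}$.

Equation~\eqref{1.1} has a unique stationary measure~$\mu_\nu$. For the Ginzburg--Landau equation in a bounded domain, Kuksin and Shirikyan~\cite{KS} showed that, as $\nu\to0$, stationary measures accumulate at invariant measures of the Schr\"odinger equation. Shirikyan~\cite{Sh} proved that mass and energy have densities under these limits. The regime was introduced as a model of turbulence, but these results do not tell whether the motion is chaotic. Let $J_{s,t}$ be the propagator in~$L^2$ of the linearisation of~\eqref{1.1} along a stationary solution. By Kingman's theorem, the limit
$$
\chi(\nu,\kappa)=\lim_{t\to\infty}t^{-1}\log\|J_{0,t}\|=\lim_{t\to\infty}t^{-1}\,\E\log\|J_{0,t}\|
$$
exists almost surely. It is called the top Lyapunov exponent, and chaos means that it is positive. For $\lambda=\kappa=0$ it equals~$-\nu$. We prove the following result.

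\begin{mt}
Let $\e>0$, and let $\ell\ge\ell_0(\e,d,\gamma)$. Then there is $c>0$ such that the following assertions hold for all sufficiently small~$\nu$.
\begin{itemize}
\item In case {\rm(A)}, we have $\chi(\nu,0)\ge\nu^{1/3+\e}$.
\item In case {\rm(B)}, we have $\chi(\nu,\kappa)\ge\nu^{1/3+\e}$ for every $\kappa\in[-\kappa_0,\kappa_0]$ outside one interval of length~$\nu^c$.
\end{itemize}
\end{mt}

A more precise statement is given in Section~\ref{s3.1}. Note that the second assertion requires no integrability, no smallness of the nonlinearity, and no knowledge of the inviscid dynamics.

For weakly damped and driven systems of finite dimension, positivity of the exponent was established by Bedrossian, Blumenthal and Punshon-Smith~\cite{BBPS}; see~\cite{BPS} for Galerkin approximations of the Navier--Stokes system. Their inequality involves the dimension and the rate of volume contraction, and both are infinite for a parabolic PDE. In the plane, the order~$\nu^{1/3}$ is known to result from the interplay of noise and shear~\cite{PW,BG,Bax26}; see also~\cite{CE,Bax25}. For the linearised Navier--Stokes equations, a finite negative lower bound was obtained in~\cite{HPRY}. Positive exponents have recently been found for the untruncated Navier--Stokes system in special situations. The papers~\cite{HS,LLS} treat degenerate forces that leave a laminar subspace invariant. The paper~\cite{SA} treats a particular deterministic force with small noise, where the exponent is governed by a planar Hopf normal form. In our setting, $\mu_\nu$ is non-degenerate and the motion is not confined near a finite-dimensional set.

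The main obstacle is the viscous term. It destroys the symplectic structure, and a growing tangent vector might leak to high frequencies and be dissipated there. We use the gauge symmetry to overcome this. Conditionally on the rest of the trajectory, the increments of the phase of~$u$ are independent Gaussian variables. Moving them into the upper half-plane changes the exponent very little, and it produces a system with an invariant cone in which growth cannot be undone. The same Gaussian variables convert the shear of the inviscid flow into growth.

Several of these ideas have classical ancestors. The use of subharmonicity is due to Herman~\cite{Her}, and monotonicity at complex energies underlies Kotani theory~\cite{Kot,AK}. Cone conditions of this type come from the theory of inertial manifolds~\cite{MPS}. The derivation of growth from a spectral gap in a unitary representation goes back to Furstenberg~\cite{Fur} and Virtser~\cite{Vir}. That noise frees a tangent vector from high frequencies was observed, by another method, in~\cite{HPRY}.

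Finally, let us say what is not proved here. We do not treat Dirichlet boundary conditions, forces with finitely many modes, or the case $\alpha=0$ with $d\ge2$, in which the required Sobolev bounds are unknown. We expect that the power~$1/3$ is sharp and that the exceptional interval is an artefact of the proof, but we establish neither.

\subsection*{Notation}
The space $L^2$ of complex-valued functions is regarded as a real Hilbert space with scalar product $(u,v)=\Re\int u\bar v\,dx$, and~$\jj$ is the operator of multiplication by~$i$. We write $(u,v)_s=(A^su,v)$ and $\|u\|_s^2=(u,u)_s$. The projection to the modes $|j|\le n$ is denoted by~$P_n$. The Cameron--Martin norm of the noise is $\|u\|_*^2=\sum_jb_j^{-2}|u_j|^2$, so that $c\|u\|\le\|u\|_*\le C\|u\|_{\ell+\gamma}$. Constants $c,C$ do not depend on~$\nu$ and~$\kappa$.

\smallskip
We set $\PP=A+\alpha A^\ell$ and
$$
X(u)=-i\PP u-i\bigl(\lambda|u|^2+\kappa\|u\|^2\bigr)u,\qquad L(u)=dX(u)=-\jj\PP+V(u).
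$$
The operator $V(u)$ is quadratic in~$u$, and its norm in~$L^2$ or~$H^\gamma$ is at most $C\|u\|_\gamma^2$. Moreover, $\jj L(u)$ is symmetric, and $L(e^{i\theta}u)=e^{\theta\jj}L(u)e^{-\theta\jj}$.

\smallskip
The letter~$u$ always stands for a stationary solution. Thus $J_{s,t}$ is the propagator of $\dot v=(L(u)-\nu A^\gamma)v$. We denote by $g_{s,t}$ and $g^n_{s,t}$ the propagators generated by $L(u)$ and $P_nL(u)P_n$. Both of them preserve the symplectic form $(\jj v,w)$.

\section{Preliminaries}
\label{s2}

\subsection{Stationary measures and a priori estimates}
\label{s2.1}
In case~(A), the equation $\dot u=X(u)$ has gauge-invariant integrals
$$
\HH_k(u)=\tfrac12\|\p_x^ku\|^2+R_k(u),\qquad k\ge1,
$$
where $R_k$ is a sum of integrals of monomials of even degrees $r\ge4$ containing $2k+2-r$ derivatives; see~\cite{GK}. In case~(B), we define only
$$
\HH_\ell(u)=\alpha^{-1}\Bigl(\tfrac12(\PP u,u)+\tfrac\lambda4\|u\|_{L^4}^4+\tfrac\kappa4\|u\|^4\Bigr).
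$$

We use the Girsanov theorem in the following form~\cite[Chapter~7]{LS}. Adding to~\eqref{1.1} an adapted drift~$f$ such that $\int\|f\|_*^2dt<\infty$ almost surely gives an absolutely continuous law on paths. Its relative entropy does not exceed $(2\nu)^{-1}\E\int\|f\|_*^2dt$.

\begin{proposition}\label{p2.1}
Equation~\eqref{1.1} has a unique stationary measure in~$H^\ell$, which does not depend on~$\kappa$. Almost surely, $u(t)\ne0$ for all~$t$. For any $p\ge1$,
\begin{equation}\label{2.1}
\E\sup_{0\le t\le1}\|u\|_\ell^p+\E\,\|u\|_{\ell+\gamma}^2(1+\|u\|_\ell)^p\le C_p.
\end{equation}
Furthermore, $\IP\{\|u\|\ge c\}\ge c$, and $\IP\{a\le\|u\|^2\le2a\}\ge c(a)>0$ for all small~$a$.
\end{proposition}

\begin{proof}
Let first $\kappa=0$. As in~\cite{KPi}, we apply It\^o's formula to powers of the integral $F=\HH_\ell+C(1+\|u\|^2)^N$ with large~$C$ and~$N$. By the Gagliardo--Nirenberg inequality, there is $\theta>0$ such that
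\begin{gather*}
F\asymp\|u\|_\ell^2+(1+\|u\|^2)^N,\qquad dF(u)A^\gamma u\ge c\bigl(F+\|u\|_{\ell+\gamma}^2\bigr)-C,\\
\|dF(u)\|+\|d^2F(u)\|\le CF^{1-\theta},
\end{gather*}
where the norms of the derivatives are taken in~$H^\ell$. Hence the drift of~$F^p$ is at most $\nu\bigl(C_p-cF^{p-1}(F+\|u\|_{\ell+\gamma}^2)\bigr)$. This gives global existence, a stationary measure, and, together with the Burkholder inequality, estimate~\eqref{2.1}.

The nonlinear term is almost surely square integrable in time in the norm $\|\cdot\|_*$. The law of any solution is therefore equivalent to that for the linear equation. The solutions of the latter never vanish, and its transition probabilities are mutually equivalent. Uniqueness now follows from Doob's theorem~\cite{DZ}, and it implies that the law of~$u$ is invariant under constant rotations. Consequently,
\begin{equation}\label{2.2}
u^\kappa(t)=\exp\Bigl(-i\kappa\int_0^t\|u\|^2ds\Bigr)u(t)
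\end{equation}
is a stationary solution for the parameter~$\kappa$, with the same one-time law.

Let $y=\|u\|^2$, $B=\sum b_j^2$, and $Q=\sum b_j^2|u_j|^2$. It\^o's formula gives
\begin{equation}\label{2.3}
\E\bigl((B-\|u\|_\gamma^2)f'(y)+Qf''(y)\bigr)=0.
\end{equation}
In particular, $\E\|u\|_\gamma^2=B$. Interpolation and~\eqref{2.1} then show that $\IP\{\|u\|\ge c\}\ge c$. Now let~$f$ be constant on $[0,a]$ and equal to $e^{-\beta y}$ for $y\ge2a$. If $y\ge2a$ and $\|u\|_\gamma^2\le2B$, then $Q\ge c(a)$. Thus, for large~$\beta$, the expression in~\eqref{2.3} is at least $\beta Be^{-\beta y}$ on $\{y\ge2a\}$. The contribution of $\{a\le y\le2a\}$ is at most $C(a)\,\IP\{a\le y\le2a\}^{1/2}$ in absolute value. This proves the last assertion.
\end{proof}

We now fix the scales used throughout the paper:
\begin{equation}\label{2.4}
\begin{gathered}
\delta=\frac{\min(\e,1/7)}{3d+2\gamma+9},\qquad m=\lfloor\nu^{-\delta}\rfloor,\qquad\eta=\nu m^{2\gamma+1},\\
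T=\lfloor\nu^{-1/3}/m\rfloor,\qquad H_1=Tm^{2d+5},\qquad H=H_1m^{d+1}.
\end{gathered}
\end{equation}
Note that $H\le\nu^{-1/2}$. We assume that $\ell\ge4\lceil11/\delta\rceil+4$, and we set $k=\lceil11/\delta\rceil$ in case~(A) and $k=\ell$ in case~(B). In particular, $m^{-k}\le\nu^{10}$ for small~$\nu$.

Let $z$ be the solution of $\dot z+z=\sqrt\nu\,\p_t\zeta$ with $z(0)=0$. For $\rho>0$, consider the event
$$
\GG=\Bigl\{\sup_{0\le t\le H}\bigl(\|u\|_\ell+\nu^{-1/2}\|z\|_\ell\bigr)\le\nu^{-\rho}\Bigr\}.
$$
By~\eqref{2.1}, we have $\IP(\GG^c)\le C_\rho\nu^{10}$. The letter~$\Lambda$ denotes various quantities of the form $C\nu^{-C\rho}$ with exponent~$C$ independent of~$\rho$. We choose~$\rho$ so small that all of them are at most~$m^{1/10}$.

\subsection{Estimates for the linearised equation}
\label{s2.2}
The first lemma is the Dirichlet quotient argument of~\cite{BT}.

\begin{lemma}\label{l2.2}
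Let $J$ be the propagator of $\dot y=(-\nu A^\gamma-\jj\PP+W(t))y$ over an interval of length $h\ge\frac12$, where $W(t)$ is bounded in~$L^2$. Let $\Sigma=\int(1+\|W\|^2)\,dt$. Then
$$
-Ch\Sigma\le\log\|J\|\le\Sigma,
$$
and the unit left and right singular vectors corresponding to~$\|J\|$ satisfy $\|v\|_\gamma^2\le C\Sigma/\nu$.
\end{lemma}

\begin{proof}
For $\NN=\|y\|_\gamma^2/\|y\|^2$, we have
$$
\tfrac12\dot\NN=\frac{-\nu\|(A^\gamma-\NN)y\|^2+(Wy,(A^\gamma-\NN)y)}{\|y\|^2}\le\frac{\|W\|^2}{4\nu},\quad
\Bigl|\frac{d}{dt}\log\|y\|+\nu\NN\Bigr|\le\|W\|.
$$
Taking a constant initial function, we obtain the bounds for~$\|J\|$. It follows that a solution realising the norm satisfies $\nu\int\NN dt\le Ch\Sigma$. Hence $\nu\NN\le C\Sigma$ at some time, and therefore also at the final time. The same argument applies to the adjoint equation.
\end{proof}

The second lemma provides almost conserved norms. For $\|u\|_\ell\le2\nu^{-\rho}$, we define the quadratic form
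$$
\sE(u)=d^2\HH_k(u)+\Lambda(\cdot,\cdot)=(\cdot,\cdot)_k+\sR(u).
$$
Integrating by parts in case~(A), we see that
\begin{equation}\label{2.5}
|\sR(u)(v,w)|\le\Lambda\|v\|_{k'}\|w\|_{k'},
\end{equation}
where $k'=k-1$ in case~(A) and $k'=1$ in case~(B). In case~(A), the same bound holds for the first two derivatives of~$\sR$ in directions of unit $H^{2k}$ norm. We take the constant in the definition of~$\sE$ so large that $\sE\ge\frac12\|\cdot\|_k^2$.

\begin{lemma}\label{l2.3}
On the event~$\GG$, the forms $\sE_t=\sE(u(t)-z(t))$ satisfy
\begin{equation}\label{2.6}
\bigl|\dot\sE_t(v,v)+2\sE_t(L(u)v,v)\bigr|\le\Lambda\sqrt\nu\,\|v\|_k^2+\nu^{-2}\|v\|^2.
\end{equation}
In case~{\rm(B)}, this remains true on the range of~$P_n$ with~$L$ replaced by~$P_nL$. In case~{\rm(A)}, we also have
\begin{equation}\label{2.7}
\bigl|d\sE(u)[X(u)](v,v)+2\sE(u)(L(u)v,v)\bigr|\le\Lambda\|v\|^2,
\end{equation}
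and~\eqref{2.5}--\eqref{2.7} hold with~$k$ replaced by~$k+1$ or~$2k+1$.
\end{lemma}

\begin{proof}
Differentiating the identity $d\HH_k(u)X(u)=0$ twice, we get
$$
d^3\HH_k(X,v,v)+2\,d^2\HH_k(Lv,v)=-d\HH_k\bigl(d^2X(v,v)\bigr).
$$
In case~(A), the gradient of~$\HH_k$ is a bounded function, which gives~\eqref{2.7}. In case~(B), it belongs to~$H^{-\ell}$, and the right-hand side is at most $\Lambda\|v\|_k\|v\|_\gamma$. By interpolation, both bounds are dominated by the right-hand side of~\eqref{2.6}.

We apply this at the point $\tilde u=u-z$. The function $\p_t\tilde u-X(\tilde u)$ is $O(\Lambda\sqrt\nu)$ in~$H^{2k}$ in case~(A), and in~$H^{-\ell}$ in case~(B). Besides, $L(u)-L(\tilde u)=O(\Lambda\sqrt\nu)$ as an operator in~$H^k$. This proves~\eqref{2.6}. Finally, in case~(B) the form $d^2\HH_k$ is proportional to $(\jj L\cdot,\cdot)$. Hence $d^2\HH_k(P_nLv,v)$ and $d^2\HH_k(Lv,v)$ both vanish.
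\end{proof}

\subsection{The phase of a solution}
\label{s2.3}
Let us divide a finite interval $[0,h]$ into intervals~$I_i$ of length~$\tau$. For a real vector $\xi=(\xi_i)$, let $\varphi_\xi$ be the continuous function such that $\varphi_\xi(0)=0$ and $\dot\varphi_\xi=\xi_i/\tau$ on~$I_i$.

\begin{lemma}\label{l2.4}
There is a representation $u=e^{i\varphi_\xi}\hat u$ with random~$\xi$ and~$\hat u$ such that, conditionally on~$\hat u$, the variables~$\xi_i$ are independent and centred Gaussian, with variances
$$
s_i^2=\nu\tau^2\Bigl(\int_{I_i}\|u\|_*^2\,dt\Bigr)^{-1}.
$$
\end{lemma}

\begin{proof}
For a deterministic vector~$a$, the process $e^{i\varphi_a}u$ satisfies~\eqref{1.1} with the additional drift $i\dot\varphi_ae^{i\varphi_a}u$ and with a rotated noise, which has the same law as~$\zeta$. Its law therefore has the density
$$
Z_a=\exp\sum_i\Bigl(a_iM_i-\frac{a_i^2}{2s_i^2}\Bigr),\qquad M_i=\frac1{\tau\sqrt\nu}\int_{I_i}(iu,d\zeta)_*.
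$$
When~$u$ is replaced by $e^{i\varphi_a}u$, the number~$s_i$ does not change, and the path functional $\xi_i=s_i^2M_i$ increases by~$a_i$. Thus $\hat u=e^{-i\varphi_\xi}u$ is unchanged, whence $\E(Z_a\,|\,\hat u)=1$ for all~$a$. Since~$s_i$ is a function of~$\hat u$, this identifies the conditional Laplace transform of~$\xi$.
\end{proof}

Let $L^2_{\mathbb C}$ be the complexification of the real space~$L^2$. On this space, $K=-i\jj$ is a Hermitian involution, and we set $[v,w]=(Kv,w)$. The flow~$g$ preserves this form, and $[w,w]=0$ for real vectors~$w$. We denote by $J^\eta_t$ the propagator on~$[0,t]$ of the equation
\begin{equation}\label{2.8}
\dot v=\bigl(L(u)-\nu A^\gamma+\eta K\bigr)v,\qquad v\in L^2_{\mathbb C}.
\end{equation}

\section{Main results}
\label{s3}

\subsection{Formulation}
\label{s3.1}
We say that the \emph{shear condition} holds with a constant $p>0$ if the event
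\begin{equation}\label{3.1}
\int_0^T\|u\|_*^2\,dt\le\frac Tp,\qquad
\frac\nu T\iint_{0<s<t<T}\|g^n_{s,t}\|^2\,ds\,dt\ge m^{-d-4}
\end{equation}
has probability at least~$p$. In case~(A), this is required for all sufficiently large~$n$, and in case~(B), for $n=m$.

\begin{theorem}\label{t3.1}
Let~\eqref{1.2} hold, and let the parameters be chosen as in Section~\ref{s2.1}. Then there are $p,c>0$ such that the following assertions hold for small~$\nu$.
\begin{itemize}
\item[\bf(i)] In case {\rm(A)}, the shear condition holds with the constant~$p$.
\item[\bf(ii)] In case {\rm(B)}, the set of $\kappa\in[-\kappa_0,\kappa_0]$ for which it fails has diameter at most~$m^{-1/2}$.
\item[\bf(iii)] Whenever it holds, $\chi(\nu,\kappa)\ge c\,\nu^{1/3}m^{-3d-4}$.
\end{itemize}
\end{theorem}

In view of~\eqref{2.4}, the Main Theorem follows. We also note a consequence.

\begin{corollary}\label{c3.2}
In case {\rm(B)}, for almost every~$\kappa\in[-\kappa_0,\kappa_0]$ we have $\chi(2^{-n},\kappa)>0$ for all large~$n$. Moreover, for all small~$\nu$, at least one of the two equations with the nonlinearities $\lambda|u|^2u$ and $\lambda\bigl(|u|^2-2(2\pi)^{-d}\|u\|^2\bigr)u$ is chaotic.
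\end{corollary}

\begin{proof}
The first assertion follows from the Borel--Cantelli lemma. For the second, note that a short interval cannot contain both~$0$ and~$-2\lambda(2\pi)^{-d}$.
\end{proof}

The proof of Theorem~\ref{t3.1} is given in Section~\ref{s3.6}. It relies on four propositions. The first of them shows that the norms of the propagators are almost multiplicative.

\begin{proposition}\label{p3.3}
Let $s+1\le t\le t'-1$, and let $\varphi$ be a deterministic Lipschitz function vanishing on~$[s,t]$. Let~$J'$ be the propagator generated by $L(e^{i\varphi}u)-\nu A^\gamma$. Then the non-negative variable
$$
D(s,t,t')=\log\|J'_{s,t}\|+\log\|J'_{t,t'}\|-\log\|J'_{s,t'}\|
$$
satisfies $(\E D^2)^{1/2}\le C\log\bigl((t'-s)/\nu\bigr)$, where~$C$ does not depend on~$\varphi$.
\end{proposition}

The second compares the linearised equation with~\eqref{2.8}.

\begin{proposition}\label{p3.4}
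We have $\E\log\|J_H^\eta\|\le\E\log\|J_{0,H}\|+CH\eta\,\nu^{-1/2}\log(1/\nu)$.
\end{proposition}

Let us set $g^*=g$ in case~(A) and $g^*=g^m$ in case~(B). An interval $I=[t_0,t_0+H_1]$ is said to be \emph{active} if
$$
\sup_{t\in I}\|g^*_{t_0,t}\|_{H^{k+1}\to L^2}>\nu^{-2}.
$$

\begin{proposition}\label{p3.5}
Let $N_a$ be the number of active intervals among $[jH_1,(j+1)H_1]$, $0\le j<m^{d+1}$. Then, on the event~$\GG$,
$$
\log\|J^\eta_H\|\ge c\,m^{-d}N_a-C\log m.
$$
\end{proposition}

\begin{proposition}\label{p3.6}
If the shear condition holds with a constant~$p$, and $\nu\le\nu_0(p)$, then $[0,H_1]$ is active with probability at least~$p/10$.
\end{proposition}

\subsection{Proof of Proposition~\ref{p3.3}}
\label{s3.2}
We regard~$D$ as a function of the path~$u$. Given $r,R,\Sigma_0\ge1$, let~$E$ be the set of paths for which
$$
D\ge r,\qquad\sup_{[t-1,t]}\|u\|_\gamma\le R,\qquad\int_s^{t'}\bigl(1+\|u\|_\gamma^4\bigr)\le\Sigma_0.
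$$
Set $Z=\Sigma_0e^{R^2}/\nu$. We shall prove that
\begin{equation}\label{3.2}
\IP(E)\le Z^Ce^{-r/12}.
\end{equation}
Taking $R^2=cr$ and $\Sigma_0=(t'-s)e^{cr}$, and using~\eqref{2.1}, we then obtain
$$
\IP\{D\ge r\}\le\bigl((t'-s)/\nu\bigr)^Ce^{-r/24}+Cr^{-4},
$$
which implies the proposition.

\smallskip
{\it Step 1: Perturbation of the path}. Let $t_1=t-\tau$, where the number~$\tau$ is chosen below and satisfies $Z^{-C}\le\tau\le cR^{-2}$. Fix $u\in E$. Let~$v$ be a top left singular vector of $J_{s,t_1}$, and let~$w$ be a top right singular vector of $J'_{t,t'}$. By Lemma~\ref{l2.2}, their $H^\gamma$ norms, and hence their $C^{1/2}$ norms, are at most~$CZ$.

For a bounded function $a(t,x)$ supported in the time interval $(t_1,t)$, we set
$$
f(a)=\bigl(J_{t_1,t}[u+a]\,v,w\bigr),
$$
where the brackets indicate the path along which the equation is linearised. Adding~$a$ affects neither $J_{s,t_1}$ nor $J'_{t,t'}$, and $\|J_{t_1,t}[u+a]\|\le C$. Consequently,
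\begin{equation}\label{3.3}
u+a\in E\quad\Longrightarrow\quad|f(a)|\le Ce^{-r}.
\end{equation}

We claim that there is a family~$\cal A$ of at most~$Z^C$ such functions with the following properties. It is independent of~$u$, its elements are bounded by~$Z^C$ in~$C^1_tH^{3\ell+\gamma}$, and for each $u\in E$ there is $a\in\cal A$ such that
\begin{equation}\label{3.4}
\bigl|\p_\epsilon^{2n}f(\epsilon a)|_{\epsilon=0}\bigr|\ge Z^{-C}.
\end{equation}
Here $n=3$ in case~(A) and $n=2$ in case~(B).

To see this, consider $a=\sum_{i=1}^n\epsilon_ih_i(t)a_i(x)$. The~$h_i$ are bumps of a fixed shape and of duration~$\vartheta$, placed at the beginning and at the end of~$(t_1,t)$, and also at its midpoint if $n=3$. The~$a_i$ are bounded by~$Z^C$ in the above Sobolev norm. The coefficient of~$\epsilon_i^2$ in $V(u+a)$ is $h_i^2V(a_i)$, while two insertions of the term linear in~$\epsilon_i$ contribute $O(Z^C\vartheta^2)$. Furthermore, the propagators are bounded in~$H^\gamma$, and over a time~$\vartheta$ they differ from the identity by $O(Z^C\vartheta^c)$ as operators from~$H^\gamma$ to~$L^2$. Duhamel's formula therefore gives
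\begin{equation}\label{3.5}
\p_{\epsilon_1}^2\cdots\p_{\epsilon_n}^2f\,\big|_{0}=c\,\vartheta^n\Bigl(\bigl(V(a_n)J\cdots JV(a_1)v,w\bigr)+O(Z^C\vartheta^c)\Bigr),
\end{equation}
where the factors~$J$ are the propagators between consecutive bumps.

Suppose that the scalar product in~\eqref{3.5} is at least~$Z^{-C}$ in modulus. Then we can take $\vartheta=Z^{-C'}$ with a large~$C'$. Since a mixed derivative is a linear combination of derivatives in finitely many fixed directions, we arrive at~\eqref{3.4}.

\smallskip
{\it Step 2: Choice of the functions~$a_i$}. Let $\sigma=Z^{-C}$ be so small that~$v$ and~$w$ are nearly constant on balls of radius~$\sigma$. On a grid of mesh~$\sigma$, choose points $x_1,x_n$ at which $|v(x_1)|\ge c$ and $|w(x_n)|\ge c$. Let $\psi_i(x)=\psi((x-x_i)/\sigma)$, where $\psi\ge0$ is a fixed bump.

In case~(A), we take $\tau=c\nu R^{-2}$ and $\sigma\ll\tau$, and we let~$x_2$ be a grid point closest to the midpoint of a shortest arc from~$x_1$ to~$x_3$. The kernel~$G^0_s$ of $e^{-s(\nu+i)A}$ is a periodised complex Gaussian. It satisfies $|G_s^0|\le2\nu^{-1/2}p_s$, where~$p_s$ is the real heat kernel with diffusivity $(1+\nu^2)/\nu$. For $s=\tau/2$ and $|x|\le2$, a single term dominates the periodisation, so that
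$$
|G_s^0(x)|\ge c\,\nu^{-1/2}p_s(x)\ge Z^{-C}.
$$
By the Dyson series and the semigroup property of~$p_s$, the kernel of~$J$ over a time~$s$ differs from~$G_s^0$ by at most $2\nu^{-1/2}p_s\bigl(\exp(C\nu^{-1/2}R^2s)-1\bigr)$. This is a small fraction of~$|G_s^0|$.

Take $a_i=c_i\psi_i$ with $|c_i|=1$, so that $V(a_i)y=-i\lambda\psi_i^2(2y+c_i^2\bar y)$. The maps $y\mapsto i(2y+c^2\bar y)$ of the plane are invertible, and those with $c^2=1,-1,i$ span~$\mathfrak{sl}_2(\R)$. Let $c_1=c_2=1$. For one of the three choices of~$c_3$, the scalar product in~\eqref{3.5} is then at least
$$
c\,\sigma^3\,|G^0_{\tau/2}(x_3-x_2)|\,|G^0_{\tau/2}(x_2-x_1)|\ge Z^{-C}.
$$

In case~(B), we send a wave packet from~$x_1$ to~$x_2$. Let $M_0=\sigma^{-3}$ and $\tau=M_0^{1-2\ell}$, and let $\PP(\xi)$ be the symbol of~$\PP$. There is $M\in(2\Z)^d$ with $|M|\asymp M_0$ such that
$$
\tau\nabla\PP(M)=x_2-x_1+O(M_0^{-1})\pmod{2\pi\Z^d}.
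$$
For $|j|\le M_0$, we have
$$
\tau\PP(M+j)=\tau\PP(M)+\tau\nabla\PP(M)\cdot j+O(|j|^2/M_0),\qquad\tau\langle M+j\rangle^{2\gamma}=O(M_0^{-1}).
$$
Moreover, $J$ differs from the free propagator by $O(\tau R^2)$. Hence $J$ maps $c'\psi_1^2e^{iM\cdot x}$, for any $c'\in\mathbb C$, to $c'e^{i\theta}\psi_2^2e^{iM\cdot x}$ with a small relative error in~$L^2$, where~$\theta$ is a fixed angle.

Take $a_i=c_i\psi_ie^{iM\cdot x/2}$. Then
$$
\bigl(V(a_i)-V(ia_i)\bigr)y=-2i\lambda c_i^2\psi_i^2e^{iM\cdot x}\bar y+O(\sigma^d\|y\|).
$$
Let us insert these differences into the scalar product in~\eqref{3.5}, with $c_1=1$ and a suitable $c_2^2\in\{1,i\}$. The result is at least~$c\,\sigma^d$ in modulus. By bilinearity, this is also true for one of the four terms of which it is composed. The claim of Step~1 is proved.

\smallskip
{\it Step 3: Probability estimate}. The next derivative of $f(\epsilon a)$ is at most~$Z^C$, so that~\eqref{3.4} persists for $|\epsilon|\le\epsilon_*=Z^{-C}$. By van der Corput's sublevel set estimate and~\eqref{3.3}, the set $\{|\epsilon|\le\epsilon_*:u+\epsilon a\in E\}$ has measure at most $Z^Ce^{-r/6}$. Let~$E_a$ be the set of paths $u\in E$ with this last property. Then $E=\bigcup_{a\in\cal A}E_a$.

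The process $u+\epsilon a$ satisfies~\eqref{1.1} with an additional drift whose norm $\|\cdot\|_*$ is at most $|\epsilon|Z^C(1+\|u\|_\ell)(1+\|u\|_{\ell+\gamma})$. By~\eqref{2.1}, the Girsanov theorem and Pinsker's inequality, its law is within $Z^C|\epsilon|$ of that of~$u$ in total variation. Therefore, for $\epsilon_0\le\epsilon_*$,
$$
\IP(E_a)\le Z^C\epsilon_0+\epsilon_0^{-1}\int_0^{\epsilon_0}\IP\{u+\epsilon a\in E_a\}\,d\epsilon\le Z^C\bigl(\epsilon_0+\epsilon_0^{-1}e^{-r/6}\bigr).
$$
Taking $\epsilon_0=\epsilon_*e^{-r/12}$ and summing over~$a$, we obtain~\eqref{3.2}.

\subsection{Proof of Proposition~\ref{p3.4}}
\label{s3.3}
We apply Lemma~\ref{l2.4} on $[0,H]$ with $\tau=1$. For $\omega\in\mathbb C^H$, let $F(\omega)$ be the logarithm of the norm of the propagator for the equation
$$
\dot v=\bigl(L(\hat u)-\nu A^\gamma-\omega_i\,\jj\bigr)v,\qquad t\in I_i=[i-1,i].
$$
For real~$\omega$, this is the linearised equation along $e^{i\varphi_\omega}\hat u$, written in a rotating frame. In particular, $F(\xi)=\log\|J_{0,H}\|$. Since $-i\eta\jj=\eta K$, we also have
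$$
F(\xi_1+i\eta,\dots,\xi_H+i\eta)=\log\|J_H^\eta\|.
$$
The function~$F$ is subharmonic in each variable, and $F(\omega)\le C(\hat u)+\sum|\Im\omega_i|$. Applying the Poisson inequality in each half-plane, we get
\begin{equation}\label{3.6}
\E\log\|J_H^\eta\|\le\eta H+\E F(\xi+Y),
\end{equation}
where $Y_1,\dots,Y_H$ are independent Cauchy variables with scale~$\eta$, which are independent of~$u$.

We remove these variables one at a time. Let $Y^i=(0,\dots,0,Y_i,\dots,Y_H)$, and condition on everything except~$\xi_i$ and~$Y_i$. The ratio of the densities of $\xi_i+Y_i$ and~$\xi_i$ at a point~$x$ is equal to
$$
\E_{Y_i}\Bigl(\cosh(xY_i/s_i^2)\,e^{-Y_i^2/2s_i^2}\Bigr)\ge1-p_i,\qquad p_i=\min(1,C\eta/s_i).
$$
Let~$J'$ be the propagator along $e^{i\varphi}u$ with $\varphi=\varphi_{Y^{i+1}}$. Whatever the real value of the $i^{\text{th}}$ variable, $F$ does not exceed
$$
F^*=\log\|J'_{0,i-1}\|+\int_{I_i}\|V(u)\|\,dt+\log\|J'_{i,H}\|,
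$$
and~$F^*$ does not depend on~$\xi_i$. It follows that
$$
\E F(\xi+Y^i)\le\E F(\xi+Y^{i+1})+\E\,p_i\bigl(F^*-F(\xi+Y^{i+1})\bigr).
$$
Now note that
$$
F^*-F(\xi+Y^{i+1})=D(0,i-1,H)+D(i-1,i,H)+\int_{I_i}\|V(u)\|\,dt-\log\|J_{i-1,i}\|,
$$
where the first term on the right is absent for $i=1$, and the second for $i=H$. By Proposition~\ref{p3.3} and Lemma~\ref{l2.2}, this variable has $L^2$ norm at most $C\log(1/\nu)$. By~\eqref{2.1}, we have $(\E p_i^2)^{1/2}\le C\eta\nu^{-1/2}$. Summing over~$i$ and using~\eqref{3.6}, we obtain the required inequality.

\subsection{Proof of Proposition~\ref{p3.5}}
\label{s3.4}
{\it Step 1: An invariant cone}. We extend~$\sE_t$ to a Hermitian form and set
$$
\KK_t(v,w)=[v,w]-\omega(t)\sE_t(v,w),\qquad\omega(t)=\bigl(1+(m+\tfrac12)^2\bigr)^{-k}e^{-\beta t},\qquad\beta=m\sqrt\nu.
$$
We write $\KK(v)=\KK_t(v,v)$. Note that $\omega\le\nu^{20}$ and $\beta H\ll m^{-2}$.

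Let $\Pi_0$ be the span of the modes $|j|\le m+\frac12$ in the eigenspace $\{K=1\}$, so that $\dim\Pi_0\le Cm^d$. The operator $K-\omega A^k$ is positive on~$\Pi_0$ and negative on its orthogonal complement. Its modulus is at least $cm^{-1}(1+\omega A^k)$ in case~(A) and at least $cm^{-2}(1+\omega A^k)$ in case~(B). By~\eqref{2.5}, the form $\omega\sR$ is bounded by $\Lambda m^{-2}(1+\omega A^k)$ and $\Lambda m^{-4}(1+\omega A^k)$, respectively. Hence, for $t\le H$,
\begin{equation}\label{3.7}
\KK_t\ge c\,m^{-2}\|\cdot\|^2\ \text{ on }\Pi_0,\qquad\KK_t<0\ \text{ on }\Pi_0^\perp.
\end{equation}

Let $v$ be a solution of~\eqref{2.8}. By~\eqref{2.5} and~\eqref{2.6},
\begin{align*}
\frac d{dt}\KK(v)&\ge(2\eta-\omega\nu^{-2})\|v\|^2-2\nu\|v\|_\gamma^2\\
&\quad+\omega\nu\|v\|_{k+\gamma}^2+\omega\bigl(\tfrac12\beta-\Lambda\sqrt\nu\,\bigr)\|v\|_k^2.
\end{align*}
Since $\|v\|_\gamma^2\le Cm^{2\gamma}(\|v\|^2+\omega\|v\|_k^2)$, we conclude that
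\begin{equation}\label{3.8}
\frac d{dt}\KK(v)\ge\DD(v):=\eta\|v\|^2+\omega\nu\|v\|_{k+\gamma}^2+\tfrac14\beta\omega\|v\|_k^2.
\end{equation}
Thus $\KK_t$ is positive on $\Pi_t=J_t^\eta\Pi_0$. In view of~\eqref{3.7}, this is a maximal positive subspace. Define
$$
x(t)=\sup_{v\in\Pi_t}\frac{\DD(v)}{\KK(v)},\qquad\varkappa(t)=\sup_{v\in\Pi_t}\frac{\|v\|^2}{\KK(v)}.
$$
Then $1\le\varkappa\le x/\eta$. Moreover, $\|v(s)\|\ge c\|v(t)\|$ for $t-\Lambda^{-1}\le s\le t$, and so~\eqref{3.7} and~\eqref{3.8} imply that $\varkappa\le\nu^{-1}$.

Take a basis of~$\Pi_0$ and let it evolve by~\eqref{2.8}. By~\eqref{3.8}, the logarithm of its Gram determinant with respect to~$\KK_t$ has derivative at least~$x(t)$. Using~\eqref{3.7} and the inequality $\KK(v)\le\|v\|^2$, we get
$$
\int_0^Hx\,dt\le\dim\Pi_0\cdot\log\bigl(Cm^2\|J_H^\eta\|^2\bigr).
$$
It remains to show that an interval $I=[t_0,t_0+H_1]\subset[0,H]$ is not active if $\int_Ix\,dt$ is less than a sufficiently small constant.

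\smallskip
{\it Step 2: Control of real vectors}. For $y\in H^k_{\mathbb C}$, set
$$
|y|_t=\sup_{v\in\Pi_t}|\KK_t(v,y)|\,\KK(v)^{-1/2}.
$$
The maximality of~$\Pi_t$ gives $\KK(y)\le|y|_t^2$. Since $\omega\sE_t(v,v)\le\|v\|^2$ on~$\Pi_t$, we also have
\begin{equation}\label{3.9}
|y|_t^2\le2\varkappa\bigl(\|y\|^2+\omega\Lambda\|y\|_k^2\bigr).
\end{equation}
Let $w$ be real, and let $y=w+\theta Kw$ with $\theta=(4\varkappa)^{-1}$. Then $[y,y]=2\theta\|w\|^2$. Applying~\eqref{3.9} to~$Kw$, we find
$$
2\theta\|w\|^2\le|y|_t^2+\omega\Lambda\|w\|_k^2\le2|w|_t^2+\theta\|w\|^2+\omega\Lambda\|w\|_k^2.
$$
Consequently,
\begin{equation}\label{3.10}
\|w\|^2\le C\varkappa\bigl(|w|_t^2+\omega\Lambda\|w\|_k^2\bigr).
\end{equation}

\smallskip
{\it Step 3: Conclusion}. Let $w(t)=g^*_{t_0,t}w_0$ with a real vector~$w_0$, and let
$$
W=\max\bigl(\|w_0\|_{k+1},\ \sup\nolimits_I\|w\|\bigr).
$$
Then $\dot w=L(u)w+f$, where $f=0$ in case~(A) and $f=-(1-P_m)V(u)w$ in case~(B). Lemma~\ref{l2.3} and Gronwall's inequality show that $\|w\|_{k+1}\le\nu^{-3/2}W$ in case~(A) and $\|w\|_k\le\nu^{-3/2}W$ in case~(B). In the latter case $w=P_mw$ and $m^{-k}\le\nu^{10}$. So in both cases,
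$$
\|w\|_{k+\gamma}+\|f\|_k\le\nu^{-3}W,\qquad\|f\|\le\nu^6W.
$$

Let $v(t)\in\Pi_t$ be a solution of~\eqref{2.8}. We differentiate $\KK_t(v,w)$ and use the invariance of $[\cdot,\cdot]$ under~$L$, the polarised form of~\eqref{2.6}, and then~\eqref{3.10}. This gives
$$
\Bigl|\frac d{dt}\KK_t(v,w)\Bigr|\le C\DD(v)^{1/2}\bigl(\eta^{1/2}\|w\|+\nu^5W\bigr)\le C\KK(v)^{1/2}\bigl(x|w|_t+x^{1/2}\nu^5W\bigr).
$$
Since $\KK(v)$ increases, we can integrate and take the supremum over~$v$. If $\int_Ix\,dt$ is small, the result is
$$
\sup_I|w|_t\le2|w|_{t_0}+CH^{1/2}\nu^5W.
$$
Combining this with~\eqref{3.9}, \eqref{3.10} and the bound $\varkappa\le\nu^{-1}$, we obtain
$$
\sup_I\|w\|\le C\nu^{-1}\|w_0\|+C\nu^4W.
$$
Hence $W\le C\nu^{-1}\|w_0\|_{k+1}$, and~$I$ is not active.

\subsection{Proof of Proposition~\ref{p3.6}}
\label{s3.5}
Fix~$n$ as in the shear condition, and let $Y_n=P_nL^2$. The symplectic group of~$Y_n$ acts on the space $L^2(Y_n)$, taken with the Lebesgue measure, by the isometries $U(g)f=f\circ g^{-1}$. We write $U_\theta=U(e^{\theta\jj})$. A unit vector~$f$ is said to be \emph{$\theta_0$-stable} if $\|U_\theta f-f\|\le\frac18$ for $|\theta|\le\theta_0$.

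\smallskip
{\it Step 1: An uncertainty principle}. Let $\theta_1,\theta_2\le1$. If~$f$ is $\theta_1$-stable and $U(g)f$ is $\theta_2$-stable, then
\begin{equation}\label{3.11}
\theta_1\theta_2\|g\|^2\le C.
\end{equation}
Indeed, unitary maps commute with the rotations. By the Cartan decomposition, we may thus assume that~$g$ acts on the first complex coordinate by the real matrix $\mathop{\rm diag}(\|g\|,\|g\|^{-1})$. Let~$\pi$ be the law, under the measure $|f|^2dx$, of the real line through this coordinate. Rotations by angles up to~$\theta_1$ change~$\pi$ by at most~$\frac18$ in total variation. Hence any arc of length~$\theta_1/4$ has measure at most~$\frac38$. The same holds for $g_*\pi$ and arcs of length~$\theta_2/4$. On the other hand, $g$ maps the complement of the arc of length~$\theta_1/4$ centred at the contracting line into an arc of length $C\theta_1^{-1}\|g\|^{-2}$. This proves~\eqref{3.11}.

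\smallskip
{\it Step 2: A spectral gap}. We apply Lemma~\ref{l2.4} on $[0,H_1]$ with a small step~$\tau$ dividing~$T$. Let~$\hat g_i$ be the Galerkin propagator along~$\hat u$ over~$I_i$. Consider the products
$$
\tilde g_{i,i'}=\hat g_{i'-1}e^{-\xi_{i'-1}\jj}\cdots\hat g_ie^{-\xi_i\jj}.
$$
They are obtained from~$g^n$, in the frame rotating with~$\varphi_\xi$, by replacing~$\varphi_\xi$ with a step function. Since~$u$ does not vanish, $\max|\xi_i|\to0$ in probability as $\tau\to0$. Hence the products approximate~$g^n$ uniformly, in probability.

Divide $[0,H_1]$ into $m^{2d+5}$ blocks of length~$T$. By the shear condition, for small~$\tau$, on each block the inequalities
\begin{equation}\label{3.12}
\tau^2\sum_is_i^{-2}\le\frac T{p\nu},\qquad\tau^2\sum_{i<i'}\|\tilde g_{i,i'}\|^2\ge\frac{T}{2\nu}\,m^{-d-4}
\end{equation}
hold with probability at least~$p/2$. Call a block \emph{good} if~\eqref{3.12} has conditional probability at least~$p/4$ given~$\hat u$. Each block is good with probability at least~$p/4$. Therefore, with probability at least~$p/8$, the proportion of good blocks is at least~$p/8$.

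Let $S_i$ be the conditional expectation of~$U_{\xi_i}$. It multiplies the $j^{\text{th}}$ harmonic of the rotation group by $\exp(-s_i^2j^2/2)$. Let~$\TT$ be the ordered product of the operators $U(\hat g_i)S_i$ over a good block. We claim that
\begin{equation}\label{3.13}
\|\TT\|^2\le1-c\,m^{-d-4}.
\end{equation}

Take a unit vector~$h$, and set $l=1-\|\TT^*h\|^2$. We may assume that~$l$ is less than a small constant depending on~$p$. Starting from~$h$ at the end of the block, define
$$
h_i=S_iU(\hat g_i)^*h_{i+1},\qquad l_i=\|h_{i+1}\|^2-\|h_i\|^2,\qquad\rho_i=1+l_i/s_i^2.
$$
Then $\sum l_i=l$. The inequality $|e^{ij\theta}-1|^2\le C(1+\theta^2/s^2)(1-e^{-s^2j^2})$ implies that
$$
\|U_\theta h_i-h_i\|^2\le C(l+\theta^2\rho_i).
$$

Let $f=\TT^*h/\|\TT^*h\|$, and let $f_i=U(\tilde g_{i_0,i})f$, where~$i_0$ is the first index of the block. Conditionally on~$\hat u$, the sequence $1-(f_i,h_i)$ is a non-negative martingale with mean at most~$l$. By Doob's inequality, with conditional probability at least $1-p/8$ we have $\|f_i-h_i\|^2\le16\,l/p$ for all~$i$. Hence there is a value of~$\xi$ for which this bound and~\eqref{3.12} both hold. For this value, each~$f_i$ is $c\rho_i^{-1/2}$-stable, and~\eqref{3.11} gives $\|\tilde g_{i,i'}\|^2\le C\sqrt{\rho_i\rho_{i'}}$. By~\eqref{3.12} and the Cauchy--Schwarz inequality,
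$$
\frac T{2\nu}\,m^{-d-4}\le C\Bigl(\tau\sum_i\sqrt{\rho_i}\Bigr)^2\le C\Bigl(T^2+\frac{lT}{p\nu}\Bigr).
$$
Since $\nu T\ll m^{-d-4}$, this proves~\eqref{3.13}.

\smallskip
{\it Step 3: Overlap of Gaussian functions}. Let ${\cal E}(u)$ be a positive quadratic form on~$Y_n$ such that ${\cal E}(e^{i\theta}u)(e^{i\theta}y)={\cal E}(u)(y)$. Let~$f_u$ be the function $\exp(-{\cal E}(u)/2)$ normalised in $L^2(Y_n)$, and let $G_t$ be the pull-back of ${\cal E}(u(t))$ by~$g^n_{0,t}$. Then
$$
\Xi:=\bigl(U(g^n_{0,H_1})f_{u(0)},f_{u(H_1)}\bigr)=\frac{(\det G_0\det G_{H_1})^{1/4}}{\det\bigl(\frac12(G_0+G_{H_1})\bigr)^{1/2}}>0.
$$
In the rotating frame, the two Gaussian functions depend only on~$\hat u$. If~$g^n$ is replaced by~$\tilde g$, then the conditional expectation of~$\Xi$ is therefore at most the product of the norms~$\|\TT\|$ over all blocks. Using~\eqref{3.13} and Chebyshev's inequality, and letting $\tau\to0$, we obtain
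\begin{equation}\label{3.14}
\IP\bigl\{\Xi\le\exp(-c\,m^{d+1})\bigr\}\ge p/9.
\end{equation}
To finish the proof, we show that the event in~\eqref{3.14} forces $[0,H_1]$ to be active, up to a probability that tends to zero with~$\nu$.

In case~(B), take ${\cal E}=\|\cdot\|^2$. If the interval is not active, then $\|g^m_{0,H_1}\|\le\nu^{-C}$. Since $\dim Y_m\le Cm^d$, we get $\Xi\ge\exp(-Cm^d\log(1/\nu))$, which is incompatible with the event in~\eqref{3.14}.

In case~(A), let $k_1=2k+1$. For $\|u\|_\ell\le\nu^{-\rho}$, let ${\cal E}(u)$ be the restriction to~$Y_n$ of the form~$\sE(u)$ of order~$k_1$, and otherwise let ${\cal E}=\|\cdot\|^2$. We stop the process when $\|u\|_\ell$ reaches~$\nu^{-\rho}$ or $\|g^n_{0,t}\|_{H^{k+1}\to L^2}$ reaches~$2\nu^{-2}$. The operators~$g^nP_n$ converge to~$g$ in the latter norm. Hence, if~$\GG$ occurs and the interval is not active, then no stopping takes place, up to a probability that tends to zero as $n\to\infty$.

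By It\^o's formula, $dG_t$ is the pull-back of a sum of four forms evaluated at $y\in Y_n$:
\begin{itemize}
\item the expression in~\eqref{2.7}, which is bounded by $\Lambda\|y\|^2dt$;
\item the truncation error $-2\sR\bigl((1-P_n)Vy,y\bigr)dt$, which is bounded by $\Lambda n^{-1/4}\|y\|_{k_1-3/4}^2dt$;
\item the viscous and It\^o terms, which are bounded by $\nu\Lambda\|y\|_{k_1-1}^2dt$;
\item the martingale term $\sqrt\nu\,d\sR(u)[d\zeta](y,y)$.
\end{itemize}
Consider the positive form
$$
\hat G_t=G_t+G_0+\nu^{-5}(1-t/H_1)\|\cdot\|_{k+1}^2.
$$
Before the stopping time, the derivative of its last term absorbs the first item of the list. We have $\hat G_t\ge G_t$, and the forms $\|\cdot\|_{k_1-3/4}^2$ and $\|\cdot\|_{k_1-1}^2$ have traces at most~$C$ relative to~${\cal E}$. Since $\log\det$ is concave, the drift of $\log\det\hat G_t$ is at most $\Lambda(\nu+n^{-1/4})$, and its quadratic variation grows at a rate at most~$\Lambda\nu$. Thus, for large~$n$, it increases by at most~$1$ with probability $1-o(1)$. In that case, if no stopping takes place,
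$$
\log\det\tfrac12(G_0+G_{H_1})-\log\det G_0\le1+C\sum_{j\in\Z}\log\bigl(1+\nu^{-5}\langle j\rangle^{-2k}\bigr)\le C\nu^{-5/2k}.
$$
Finally, $\det g^n=1$, and~\eqref{2.5} gives $|\log\det G_{H_1}-\log\det G_0|\le\Lambda$. Since $k\ge11/\delta$, we conclude that $\Xi\ge e^{-m}$. This is again incompatible with the event in~\eqref{3.14}.

\subsection{Proof of Theorem~\ref{t3.1}}
\label{s3.6}
In what follows, $o(1)$ refers to the limit $\nu\to0$. Note that $\nu T^3\asymp m^{-3}$. By~\eqref{2.1}, the first inequality in~\eqref{3.1} fails with probability at most~$Cp$. Note also that, on~$\GG$, the quantity $\|u\|^2$ changes by~$o(1)$ on~$[0,T]$, with probability $1-o(1)$.

\medskip
{\it Proof of~{\rm(i)}}. We use the following known facts. The flow~$S^t$ of $\dot u=X(u)$ is real analytic in~$L^2$; see~\cite{Bou}. By~\cite[Theorem~20.2]{GK}, there is a real analytic diffeomorphism $\Phi:L^2\to\ell^2(\Z)$ with the properties below. It restricts to a diffeomorphism of the corresponding Sobolev spaces of each integer order, $\Phi(0)=0$, and $d\Phi(0)$ is the Fourier transform. On the space~$h^1$ of order one, the flow $\Psi^t=\Phi S^t\Phi^{-1}$ has the form $(\Psi^tz)_j=e^{-iW_jt}z_j$, where the~$W_j$ are analytic functions of the actions~$|z_l|^2$. For each~$j$,
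$$
W_j=\langle j\rangle^2+\frac\lambda{2\pi}\bigl(2\|z\|^2-|z_j|^2\bigr)+O(\|z\|_{h^1}^4);
$$
see also~\cite[Section~4.1]{MP}.

Let $(N(z)y)_j=z_j\,dW_j(z)y$. Then $d\Psi^t(z)y=e^{-iWt}(y-itN(z)y)$, whence
$$
\|d\Phi(S^tu)\,dS^t(u)w\|^2=n_0+n_1t+n_2t^2,\qquad n_2=\|N(\Phi(u))\,d\Phi(u)w\|^2.
$$
Taking $t=0,\pm1$, we see that the $n_i(u;w)$ are bounded quadratic forms in $w\in L^2$. They depend analytically on~$u$ in an $L^2$ ball centred at zero, in which $n_0\asymp\|w\|^2$. Along the inviscid flow and its linearisation,
$$
\dot n_0=n_1,\qquad\dot n_1=2n_2,\qquad\dot n_2=0.
$$
Since $n_2\ge0$ and its second derivative in~$u$ is bounded, we have $\|d_un_2\|\le C\sqrt{n_2}\,\|w\|$ in a smaller ball.

The map~$\Psi^1$ is odd and analytic in~$\ell^2$. By the formula for~$W_j$, its cubic Taylor term satisfies $\|\Psi_3(z)\|\ge c\|z\|^3$. Therefore, for small~$z$,
$$
\|N(z)z\|=\|d\Psi^1(z)z-\Psi^1(z)\|=2\|\Psi_3(z)\|+O(\|z\|^5)\ge c\|z\|^3.
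$$
Fix a small~$a$ and a time $s\le T/3$. By Proposition~\ref{p2.1}, we have $a\le\|u(s)\|^2\le2a$ with probability at least $p_1>0$. On this event, let
$$
w(t)=g_{s,t}\,d\Phi(u(s))^{-1}\Phi(u(s)).
$$
Then $n_2(s)\ge c$, while $\|w(s)\|$ and all the~$|n_i(s)|$ are at most~$C$.

We apply It\^o's formula to $n_i(u(t);w(t))$. We stop when $\|u\|^2=3a$, $\|u\|_\ell=\nu^{-\rho}$, $n_2=C_0$, or $n_0=C_0T^2$, where~$C_0$ is large. Up to time~$T$, the viscous and It\^o terms contribute $O(\Lambda\nu T^3)=o(1)$. The martingale term has quadratic variation $O(\nu T^3)=o(1)$ for~$n_2$, and $O(\nu T^5)=o(T^2)$ for~$n_0$ and~$n_1$. Thus, up to an event of probability~$o(1)$, no stopping takes place and
$$
n_0(t)=n_2(s)(t-s)^2+o(T^2),\qquad s\le t\le T.
$$
In particular, $\|g_{s,t}\|\ge cT$ for all $t\in[2T/3,T]$, with probability at least~$p_1/2$.

By Fubini's theorem, with probability at least~$p_1/4$ this happens for a proportion at least~$p_1/4$ of the times $s\le T/3$. In that case,
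$$
\frac\nu T\iint\|g_{s,t}\|^2ds\,dt\ge c\,\nu T^3\gg m^{-5}.
$$
Since $\liminf_n\|g^n_{s,t}\|\ge\|g_{s,t}\|$, Fatou's lemma gives the shear condition for a small~$p$.

\medskip
{\it Proof of~{\rm(ii)}}. Let $u$ and~$L$ correspond to $\kappa=0$, and let $y=P_mu$. In view of~\eqref{2.2}, after a rotation of the frame, the Galerkin propagator for the parameter~$\kappa$ is generated by
$$
L_\kappa w=P_mL(u)w-2\kappa\,(y,w)\,iy.
$$
Thus all these propagators are defined over the same path. By gauge invariance, $L(u)(iu)=iX(u)$. Together with $(y,iy)=0$, this gives, for any~$\kappa$,
\begin{equation}\label{3.15}
d(iy)=\bigl(L_\kappa(iy)+r\bigr)dt+\sqrt\nu\,iP_m\,d\zeta,\qquad\|r\|\le\Lambda\nu\ \text{ on }\GG.
\end{equation}

Suppose that the shear condition fails for two values $\kappa_1,\kappa_2$ such that $|\kappa_2-\kappa_1|>m^{-1/2}$. Let $g_1,g_2$ be the corresponding propagators. Choose $s_0\in[0,T/3]$ and $t_0\in[2T/3,T]$ uniformly at random and independently of~$u$. By Chebyshev's inequality, with probability $1-Cp-o(1)$ we have, for $i=1,2$,
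\begin{equation}\label{3.16}
\nu\int_{s_0}^{t_0}\bigl(\|g_i(s_0,s)\|^2+\|g_i(s,t_0)\|^2\bigr)ds+\nu T\|g_i(s_0,t_0)\|^2\le m^{-d-7/2}.
\end{equation}
By Proposition~\ref{p2.1}, if~$p$ is small, then with probability bounded away from zero we have simultaneously~\eqref{3.16}, the event~$\GG$, and $c\le\|y\|\le C$ on~$[s_0,t_0]$. We work on this event and discard subsets of probability~$o(1)$.

Let $w_i(t)=g_i(s_0,t)y(s_0)$. Since $L_{\kappa_1}$ preserves the symplectic form, \eqref{3.15} implies that
$$
d(y,w_1)=O(\Lambda\nu\|w_1\|)\,dt+\sqrt\nu\,(w_1,d\zeta).
$$
By~\eqref{3.16}, we get $(y,w_1)=\|y(s_0)\|^2+o(1)$ on $[s_0,t_0]$. Hence the function $\Theta(t)=\int_{s_0}^t(y,w_1)\,ds$ satisfies $|\Theta|\le CT$ and $\Theta(t_0)\ge cT$.

Set $\tilde w=w_1-2(\kappa_2-\kappa_1)\Theta\,iy$. It follows from~\eqref{3.15} that
$$
d\tilde w=L_{\kappa_2}\tilde w\,dt-2(\kappa_2-\kappa_1)\,\Theta\,\bigl(r\,dt+\sqrt\nu\,iP_m\,d\zeta\bigr).
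$$
Therefore,
\begin{equation}\label{3.17}
\|\tilde w(t_0)-w_2(t_0)\|\le C|\kappa_2-\kappa_1|\,T\Bigl(\Lambda\nu\int_{s_0}^{t_0}\|g_2(s,t_0)\|\,ds+\|g_2(s_0,t_0)M\|\Bigr),
\end{equation}
where
$$
M=\sqrt\nu\int_{s_0}^{t_0}T^{-1}\Theta(s)\,g_2(s_0,s)^{-1}\,iP_m\,d\zeta.
$$
The first term in the brackets in~\eqref{3.17} is~$o(1)$.

To estimate the second, we use a self-normalised bound as in~\cite{PKL}. Let~$B$ be the matrix quadratic variation of~$M$. Integrating the inequality $\E\exp\bigl((a,M)-\frac12(Ba,a)\bigr)\le1$ with respect to a centred Gaussian law of~$a$ with covariance~$\nu^{-1}$, we obtain
$$
\E\Bigl[\det(1+B/\nu)^{-1/2}\exp\Bigl(\tfrac12\bigl((\nu+B)^{-1}M,M\bigr)\Bigr)\Bigr]\le1.
$$
Symplectic maps satisfy $\|g^{-1}\|=\|g\|$. So~\eqref{3.16} gives $\log\det(1+B/\nu)\le Cm^d\log(1/\nu)$. Outside an event of probability~$o(1)$, the same bound then holds for $((\nu+B)^{-1}M,M)$. Writing $g=g_2(s_0,t_0)$, we deduce that
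\begin{align*}
\|gM\|^2&\le Cm^d\log(1/\nu)\,\|g(\nu+B)g^{\top}\|\\
&\le Cm^d\log(1/\nu)\,\nu\Bigl(\|g\|^2+\int_{s_0}^{t_0}\|g_2(s,t_0)\|^2ds\Bigr)=o(1).
\end{align*}
Inequality~\eqref{3.17} and the definition of~$\tilde w$ now imply that
$$
\|w_1(t_0)\|+\|w_2(t_0)\|\ge c\,|\kappa_2-\kappa_1|\,T\ge c\,m^{-1/2}T.
$$
On the other hand, by~\eqref{3.16} the left-hand side is at most $Cm^{-d/2-1/4}T$. This contradiction proves~(ii).

\medskip
{\it Proof of~{\rm(iii)}}. By Proposition~\ref{p3.6} and stationarity, $\E N_a\ge pm^{d+1}/10$. On~$\GG$, we use Proposition~\ref{p3.5}. The complement of~$\GG$ has probability at most~$C\nu^{10}$, and there we use the lower bound of Lemma~\ref{l2.2}, whose proof applies equally to~\eqref{2.8}. This gives
$$
\E\log\|J_H^\eta\|\ge c\,m-C\log m.
$$
In view of~\eqref{2.4},
$$
H\eta\,\nu^{-1/2}\log(1/\nu)\le\nu^{1/6}m^{3d+2\gamma+6}\log(1/\nu)=o(1).
$$
Setting $a(h)=\E\log\|J_{0,h}\|$, we conclude from Proposition~\ref{p3.4} that $a(H)\ge c\,m$.

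By Proposition~\ref{p3.3} with $\varphi=0$, we have $a(2h)\ge2a(h)-C\log(h/\nu)$ for $h\ge1$. Iterating this inequality, we obtain
$$
\chi=\lim_{j\to\infty}\frac{a(2^jH)}{2^jH}\ge\frac{a(H)-C\log(H/\nu)}H\ge\frac{c\,m}H\ge c\,\nu^{1/3}m^{-3d-4}.
$$
This completes the proof of Theorem~\ref{t3.1}.

\end{document}
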